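\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,slashed}
\numberwithin{equation}{section}
\newtheorem{thmi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sfh}{\mathsf h}
\newcommand{\sfk}{\mathsf k}
\newcommand{\sn}{\slashed\nabla}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
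\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Stability of hyperbolic AdS black holes]{Non-linear stability of anti-de Sitter black holes with hyperbolic horizons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the static anti-de Sitter black holes whose horizon is a closed hyperbolic surface are asymptotically stable solutions of the Einstein vacuum equation in $3+1$ dimensions. The boundary condition is the reflecting one, which fixes the conformal metric at infinity. We make no symmetry assumptions, and we treat every genus $\geq2$ and every subextremal mass. Small smooth perturbations converge exponentially fast to the black hole with the same total mass. The proof uses a gauge for the conformal tractor connection which is anchored at infinity and has no residual freedom, together with a resonance-free half plane for the linearized equation.
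\end{abstract}

\maketitle

\section{Introduction}

Asymptotically anti-de Sitter (AdS) solutions of the Einstein vacuum equation
\begin{equation}\label{EqEin}
\Ric(g)+3g=0,
\end{equation}
with $g$ of signature $(-,+,+,+)$, have a timelike conformal boundary. The standard boundary condition fixes the conformal metric there. When this metric is static, no energy leaves the spacetime, and a perturbation can only decay by falling into a black hole. On Schwarzschild--AdS and Kerr--AdS spacetimes this mechanism is very weak: linear waves decay only logarithmically, and non-linear instability has been conjectured \cite{HS1,HS2}. We show here that black holes whose horizon has genus at least two are non-linearly stable.

Let $(\Sigma,\gamma)$ be a closed, connected, oriented surface of curvature $-1$. The hyperbolic black hole of mass $m$ is
\[
g_m=-f\,d\tilde t^2+f^{-1}dr^2+r^2\gamma,\qquad f=r^2-1-\frac{2m}r .
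\]
It has a non-degenerate event horizon exactly when $m>-1/(3\sqrt3)$. Put
\[
x=\frac1r,\qquad s=x\sqrt{1+2mx},\qquad \mu=x^2f=1-s^2,\qquad t=\tilde t-\int_0^x\frac s\mu\,dx .
\]
Then
\begin{equation}\label{EqBg}
\bar g_m:=x^2g_m=-dt^2+(dx-s\,dt)^2+\gamma .
\end{equation}
This is smooth at the conformal boundary $x=0$ and across the horizon $x=x_h$, where $x_h$ is the first positive root of $\mu$. Fix $m_0>-1/(3\sqrt3)$, and fix $x_1>x_h(m_0)$ with $1+3m_0x_1>0$. For $m$ near $m_0$ we have
\begin{equation}\label{EqS}
s(0)=0,\qquad s(x_1)>1,\qquad s'=\frac{1+3mx}{\sqrt{1+2mx}}>0\ \text{ on }[0,x_1].
\end{equation}

Let $X=[0,x_1]\times\Sigma$. By a \emph{solution} on $[0,T]\times X$ we mean a metric $g$ solving \eqref{EqEin} in $x>0$ such that $\bar g=x^2g$ is smooth and Lorentzian down to $x=0$, and
\begin{equation}\label{EqBC}
\bar g=-dt^2+dx^2+\gamma\quad\text{at }x=0.
\end{equation}
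Thus the conformal boundary is $(\R\times\Sigma,-dt^2+\gamma)$, and the level sets of $t$ meet it orthogonally. The rest of \eqref{EqBC} is a normalization of the coordinates.

Initial data $(\sfh,\sfk)$ on $X$ are \emph{admissible} if they are the first and second fundamental forms of $\{t=0\}$ in a solution defined for small $t\geq0$. By Friedrich's local existence theorem \cite{Fr1}, this amounts to the constraint equations, smoothness at the conformal boundary, and the compatibility conditions at the corner. For example, the last two conditions are automatic if the data agree near $x=0$ with the data $(\sfh_m,\sfk_m)$ of some $g_m$. Admissible data have a conserved total mass, see \eqref{EqMass}.

\begin{thmi}\label{ThmMain}
Given $(\Sigma,\gamma)$, $m_0$ and $x_1$ as above, there exist $N\in\mathbb N$ and $\eps_0,\beta,C>0$ with the following property. Let $(\sfh,\sfk)$ be admissible initial data with total mass $m$, and suppose
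\[
\eps:=\|x^2(\sfh-\sfh_{m_0})\|_{C^N(X)}+\|x(\sfk-\sfk_{m_0})\|_{C^N(X)}\leq\eps_0 .
\]
Then $|m-m_0|\leq C\eps$, and there is a solution $g$ of \eqref{EqEin} and \eqref{EqBC} on $[0,\infty)\times X$ with these data such that
\[
\|x^2(g-g_m)\|_{C^k([t,t+1]\times X)}\leq C_ke^{-\beta t},\qquad t\geq0,
\]
for every $k$. For $k\leq2$ one can take $C_k=C\eps$.
\end{thmi}

The hypersurface $\{x=x_1\}$ is spacelike for $g$ and lies inside the black hole. The solution therefore has a future complete conformal boundary and contains the whole region visible from it. The boundary stress-energy tensor is determined by three derivatives of $\bar g$, so it converges exponentially to that of $g_m$.

To our knowledge, Theorem~\ref{ThmMain} is the first non-linear stability theorem without symmetry assumptions for an asymptotically AdS solution of \eqref{EqEin} with reflecting boundary conditions. The genus enters through the null geodesics of the conformal boundary. These are trapped, and they are exponentially unstable in the $x$-direction because $s'(0)>0$. For spherical horizons they are stable, and for toroidal horizons the instability is degenerate. We prove nothing in those two cases, and we do not try to optimize $N$ or $\beta$.

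\subsection{Outline of the proof}

We describe $g$ by the conformal tractor connection of $\bar g$ and by the rescaled Weyl tensor, both of which are smooth at $x=0$. We fix the gauge by prescribing the connection along the conformal boundary and along the lines on which only $x$ varies. The connection is then obtained from the Weyl tensor by solving an ordinary differential equation in $x$ on each time slice. No gauge freedom is left, so there are no pure gauge modes to remove. Since the mass is conserved, the final state is known from the start.

In this gauge, the Bianchi equations bound the $H^k$ norm of the perturbation by $C_ke^{C_*t}$, with $C_*$ \emph{independent of $k$}. By interpolation, it then suffices to prove exponential decay in $L^2$, and in doing so we may lose any fixed number of derivatives.

For this we reduce the linearized equation to master equations $(\bar\Box-V)\Psi=0$ on $\cN=\R_t\times[0,x_1]$, where
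\begin{equation}\label{EqBox}
\bar\Box=-\pa_t^2-(2s\pa_x+s')\pa_t+\pa_x\mu\pa_x .
\end{equation}
With $H=\lambda+2+6mx>0$, the potentials and the boundary conditions at $x=0$ are
\begin{equation}\label{EqMaster}
\begin{aligned}
&\text{scalar type:}&V&=\lambda(\lambda+2)H^{-1}+H\bigl(\mu(H^{-1})'\bigr)',&&\pa_x(H\Psi)=0;\\
&\text{vector type:}&V&=\lambda-6mx,&&\Psi=0;\\
&\text{tensor type:}&V&=2x^{-2}+2mx,&&\Psi=\cO(x^2).
\end{aligned}
\end{equation}
In the first line, $\lambda>0$ is an eigenvalue of the Laplacian on $\Sigma$. In the second, $\lambda\geq0$ is an eigenvalue of the Hodge Laplacian on coclosed $1$-forms. In the third we set $\lambda=0$. Let $P(\sigma)=e^{i\sigma t}(-\bar\Box+V)e^{-i\sigma t}$. The main linear result is:

\begin{thmi}\label{ThmRes}
There exist $\alpha,C>0$ such that for all $m$ near $m_0$, all three types, all $\lambda$, and all $\sigma$ with $\Im\sigma\geq-\alpha$,
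\[
\|v\|_{L^2(0,x_1)}\leq C\|P(\sigma)v\|_{L^2(0,x_1)}
\]
for every $v\in C^\infty([0,x_1])$ which satisfies the boundary condition in \eqref{EqMaster}.
\end{thmi}

\subsection{Previous and related work}

Our starting point is the work of Hintz and Vasy \cite{HV1} on differential forms on static spacetimes of arbitrary topology bounded by horizons. They exclude non-zero resonances in $\Im\sigma\geq0$ by positivity and boundary pairing, with the black hole stability problem as a motivation. Our treatment of bounded frequencies follows this pattern. They later proved the non-linear stability of slowly rotating Kerr--de Sitter black holes \cite{HV2}; see also \cite{HPV}. Fang \cite{Fa} gave a second proof, which closes by interpolating between decay at low regularity and growth at high regularity, and we use that idea. For Kerr black holes, see \cite{Hi,Sz} and the references there.

For negative cosmological constant, the earlier non-linear stability theorems for black holes that we know of assume symmetry. They are due to Holzegel and Smulevici \cite{HS3} and to Dunn and Warnick \cite{DW}, for the Einstein--Klein--Gordon system in spherical and toroidal symmetry. Without symmetry, Graf and Holzegel \cite{GH} proved linear stability of Schwarzschild--AdS with logarithmic decay, and \cite{HLSW} treats linear fields on AdS with dissipative boundary conditions. Results in the direction of instability include \cite{BR,Mo} for AdS itself, and the weak turbulence found by Kehle and Moschidis \cite{KM} for non-linear waves on Schwarzschild--AdS. Heuristic arguments for the stability of many asymptotically AdS solutions are given in \cite{DHMS}.

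The geometry of $g_m$ is described in \cite{BLP}. Master equations of Regge--Wheeler and Zerilli type for these spacetimes are due to Kodama and Ishibashi \cite{KI}, and mode stability was studied by Birmingham and Mokhtari \cite{BM}. The Robin condition in \eqref{EqMaster} is the analogue of that of Michalogiorgakis and Pufu \cite{MP}. Since we need source terms, we rederive the equations, in the covariant form of \cite{GS,ST,MaP}. The multiplier used at high frequencies is a version of the commutation method of Holzegel and Kauffman \cite{HK} and Mavrogiannis \cite{Ma}.

Friedrich \cite{Fr1} introduced the use of the conformal Cartan connection to write \eqref{EqEin} as transport equations coupled to the Bianchi system. His transport equations run along timelike curves. Ours run inwards from infinity, as in the characteristic numerical scheme of Chesler and Yaffe \cite{CY}. The favorable sign obtained by commuting with $\pa_x$ is the red-shift effect \cite{DR}.

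\subsection{Structure of the paper}

Section~\ref{SecSetup} constructs the gauge, and Section~\ref{SecEnergy} proves the energy estimates. Section~\ref{SecMaster} derives the master equations and recovers the perturbation from their solutions. Theorem~\ref{ThmRes} is proved in Section~\ref{SecRes}, and Theorem~\ref{ThmMain} in Section~\ref{SecProof}. All constants are uniform for $m$ near $m_0$. We write $\cO(x^j)$ for $x^j$ times a smooth quantity, $\sn$ for the connection of $\gamma$, and $\pa_i$ for coordinate vector fields on $\R_t\times\Sigma$.

\section{Geometric setup}\label{SecSetup}

\subsection{Conformal infinity and local existence}

We recall some standard facts \cite{AM,FG,Fr1}. Near $x=0$, a solution has the normal form
\begin{equation}\label{EqFG}
\varrho^2g=d\varrho^2+g_{(0)}+\varrho^2g_{(2)}+\varrho^3g_{(3)}+\cO(\varrho^4),\qquad g_{(0)}=-dt^2+\gamma .
\end{equation}
Here $g_{(2)}$ is determined by $g_{(0)}$, and $g_{(3)}$ is trace-free and divergence-free. Hence the \emph{total mass}
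\begin{equation}\label{EqMass}
\frac3{4|\Sigma|}\int_{\{t\}\times\Sigma}g_{(3)}(\pa_t,\pa_t)
\end{equation}
is independent of $t$. For $g_m$ it equals $m$.

The rescaled Weyl tensor $W=x^{-1}\mathrm{Weyl}(\bar g)$ is smooth, and
\begin{equation}\label{EqBianchi}
\bar\nabla^cW_{cdef}=0.
\end{equation}
At $x=0$, the tensor $W(\pa_x,\pa_i,\pa_x,\pa_j)$ is a fixed non-zero multiple of $g_{(3)}$, and $W(\pa_x,\pa_i,\pa_j,\pa_k)$ is a multiple of the Cotton tensor of $g_{(0)}$. The Ricci tensor of $g_{(0)}$ is parallel, so
\begin{equation}\label{EqWBC}
W(\pa_x,\pa_i,\pa_j,\pa_k)=0\quad\text{at }x=0.
\end{equation}

The only existence result we use is the following; see also the summary in \cite{Fr2}.

\begin{thm}[Friedrich \cite{Fr1}]\label{ThmFr}
Consider data $(\sfh,\sfk)$ satisfying the constraint equations for \eqref{EqEin}, such that $x^2\sfh$, $x\sfk$ and the rescaled Weyl tensor extend smoothly to a compact boundary $\{x=0\}$. Prescribe a smooth Lorentzian conformal structure on $\R\times\{x=0\}$, orthogonal to the initial slice and compatible with the data to all orders at the corner. Then there is a local in time solution of \eqref{EqEin} with a smooth conformal boundary which induces these initial and boundary data. It is unique up to diffeomorphisms.
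\end{thm}

The hypotheses hold on the final slice $\{T\}\times X$ of a solution close to $g_m$, and on an admissible initial slice. By finite speed of propagation we need the theorem only near $x=0$. Elsewhere we use the usual Cauchy problem in wave gauge, with the data extended arbitrarily past $x=x_1$. This gives a smooth conformal metric near $\{T\}\times X$ which solves \eqref{EqEin} in the domain of dependence of the slice and the conformal boundary.

\subsection{The tractor connection}

A Lorentzian $4$-manifold $(M,\bar g)$ with Schouten tensor $\mathsf P$ carries the bundle $\cT=\R\oplus T^*M\oplus\R$, with the quadratic form $2v^+v^-+|v|^2_{\bar g}$ and the metric connection
\begin{equation}\label{EqTractor}
D_c(v^+,v_d,v^-)=\bigl(\bar\nabla_cv^+-v_c,\ \bar\nabla_cv_d+\bar g_{cd}v^-+\mathsf P_{cd}v^+,\ \bar\nabla_cv^--\mathsf P_{cd}v^d\bigr).
\end{equation}
The null section $Z=(0,0,1)$ satisfies $\la DZ,DZ\ra=\bar g$. We need three facts from \cite{BEG}.
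\begin{enumerate}
\item The tractor bundle of $\vartheta^2\bar g$, with its metric and connection, is canonically isomorphic to that of $\bar g$. The isomorphism depends on the $1$-jet of $\vartheta$, and the null section of $\vartheta^2\bar g$ corresponds to $\vartheta Z$.
\item If $x^{-2}\bar g$ solves \eqref{EqEin}, there is a section $I=(x,dx,I^-)$ with $DI=0$ and $\la I,I\ra=1$. Note that $\la I,Z\ra=x$.
\item With $\mathsf C$ the Cotton tensor, the curvature of $D$ is
\[
\cK_{cd}(v^+,v,v^-)=(0,\ \mathrm{Weyl}_{cde}{}^fv_f+\mathsf C_{cde}v^+,\ -\mathsf C_{cde}v^e).
\]
\end{enumerate}
In particular $\cK Z=0$. For a solution, $\cK I=0$ gives $\mathsf C_{cde}=-W_{cde}{}^f\bar\nabla_fx$. Thus $\cK$ is linear in $W$, with coefficients which are smooth at $x=0$.

Let $\cT_m,D^m,\cK_m,W_m$ be the objects belonging to $\bar g_m$. An \emph{identification} is an isometry $G\colon\cT_m\to\cT$ which takes the sections $Z,I$ of $g_m$ to those of the solution $g$. Given one, we write
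\[
G^{-1}DG=D^m+a .
\]
Then $a$ is a $1$-form with values in $\mathfrak{so}(\cT_m)$, $aI=0$, and
\begin{equation}\label{EqMetric}
\bar g=\la D^mZ+aZ,\,D^mZ+aZ\ra .
\end{equation}
The map $(D^m+a)Z$ mod $Z$ is an isometry from $(TM,\bar g)$ to the \emph{fixed} bundle
\[
E=Z^\perp/\R Z=\R e_0\oplus\R e_1\oplus T\Sigma,
\]
where $e_0,e_1$ correspond to $\pa_t+s\pa_x,\pa_x$ when $a=0$. We regard $W$ as a Weyl tensor on $E$, and put
\[
u=W-W_m .
\]

\begin{lemma}\label{LemmaAlg}
For small $a$, the following are smooth, $t$-independent functions of the value of $a$: the vector fields $\mathsf e_c(a)$ corresponding to a frame $e_c$ of $E$, the map $G$, and the coefficients of the Levi-Civita connection of $\bar g$, viewed as a connection on $E$. The curvature $\cK$ is a smooth function of the values of $a$ and $u$.
\end{lemma}

\begin{proof}
The splitting of $\cT$ is determined algebraically by $Z$ and $DZ$. Its last summand is $\R Z$, and its middle summand is the range of $DZ$. Its first summand is spanned by the null vector which is orthogonal to this range and has product $1$ with $Z$. Since $DZ=D^mZ+aZ$, this proves the claims about $\mathsf e_c$, $G$ and $\cK$.

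Represent a section of $E$ by a fixed section $(0,v,v^-)$ of $Z^\perp$. By \eqref{EqTractor}, $\bar\nabla v$ is the middle component of its $(D^m+a)$-derivative, minus $v^-\bar g$. No derivative of $a$ occurs in this expression.
\end{proof}

Along $x=0$ there is a distinguished identification $G_\pa$. There the vectors $Z,I,D_iZ$ span $Z^\perp$ and have the same Gram matrix for $g$ and $g_m$, so a unique isometry $G_\pa$ matches them. It satisfies
\begin{equation}\label{EqGbdy}
G_\pa^{-1}D_iG_\pa=D_i^m .
\end{equation}
Indeed, the compactifications \eqref{EqFG} of $g$ and $g_m$ have the same $2$-jet at the boundary. This gives an isomorphism along the boundary which preserves $Z$, $I$ and the connection, and it must be $G_\pa$.

\subsection{The radial gauge}

From now on, $(\sfh,\sfk)$ and $m$ are as in Theorem~\ref{ThmMain}.

\begin{lemma}\label{LemmaData}
We have $|m-m_0|\leq C\eps$. There is an identification $G_0$ over $\{t=0\}$, equal to $G_\pa$ at $x=0$, such that $u|_{t=0}$ and $b_0:=G_0^{-1}D_xG_0-D^m_x$ are bounded by $C\eps$ in $C^{N-10}(X)$.
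\end{lemma}

\begin{proof}
We first compare with $g_{m_0}$. Let $\nu$ be the $\bar g$-unit normal of the slice, so that $\nu(x)=\cO(x)$. Replacing $x$ by $x+tx^2e$, with $e\in C^\infty(X)$, affects neither the data nor \eqref{EqBC}. We may thus assume $\nu(x)=s+xc$ with $c\in C^\infty(\Sigma)$.

The second fundamental form for $\bar g$ is $x\sfk+x\nu(x)\sfh$. By \eqref{EqBC} it vanishes on $T\Sigma$ at $x=0$. This determines $c$ and shows that it has size $\cO(\eps)$. Hence $dx$ and the connection $\bar\nabla$ on $\R\nu\oplus TX$ are determined along the slice by the data. The identities $\la I,I\ra=1$ and $D_xI=0$ give
\[
2xI^-=1-|dx|_{\bar g}^2,\qquad x\,\mathsf P(\pa_x,\cdot)=-\bar\nabla_{\pa_x}dx-I^-\bar g(\pa_x,\cdot),
\]
and the Gauss--Codazzi equations express $x^3W$ through two derivatives of the data. Division by $x$ costs one derivative when the quotient is smooth. So $I$, $D_x$ and $W$ are $\cO(\eps)$-close to their values for $g_{m_0}$. In particular $|m-m_0|\leq C\eps$, and we may replace $m_0$ by $m$.

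Finally, $Z$ and $I$ are independent, with the same Gram matrix for $g$ and $g_m$. By Witt's theorem, the pointwise identifications near the identity of $\R\oplus(\R\nu\oplus TX)\oplus\R$ form a smooth bundle of balls over $X$. We extend $G_\pa$ to a section $G_0$ of this bundle which is $\cO(\eps)$-close to the identity.
\end{proof}

Fix a smooth function $\chi(t)$ with $\chi(0)=1$ and $\chi=0$ for $t\geq\frac12$. Put $b=\chi b_0$, and note that $bI=0$.

\begin{definition}
A solution with an identification is \emph{in radial gauge} if $a(\pa_x)=b$ everywhere and $a_i:=a(\pa_i)=0$ at $x=0$.
\end{definition}

In this gauge, the $(\pa_x,\pa_i)$ component of the curvature of $D^m+a$ gives
\begin{equation}\label{EqTransport}
D^m_xa_i=D_i^mb-[b,a_i]+(\cK-\cK_m)(\pa_x,\pa_i),\qquad a_i|_{x=0}=0 .
\end{equation}
By Lemma~\ref{LemmaAlg}, this is a regular ordinary differential equation which determines $a$ from $u$ and $b$.

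\begin{lemma}\label{LemmaExtend}
If $\eps$ is small, the data have a development in radial gauge on $[0,\delta]\times X$ for some $\delta>0$, with $G=G_0$ at $t=0$. A solution in radial gauge on $[0,T]\times X$ for which $\sup|a|$ is small extends, in radial gauge, to a longer time interval.
\end{lemma}

\begin{proof}
Let $\bar g$ be the compactified metric near $\{T\}\times X$ provided by Theorem~\ref{ThmFr}, with $T=0$ for the first claim. We scale it to induce $g_{(0)}$ on the boundary, and denote its conformal factor by $\Omega$. We look for a map $\phi$ into this spacetime, a function $\vartheta>0$, and an isometry $G\colon\cT_m\to\phi^*\cT$ with
\begin{equation}\label{EqGaugeODE}
GZ=\vartheta Z,\qquad (\phi^*D)_xG=G(D^m_x+b),\qquad (\phi,\vartheta,G)|_{x=0}=(\mathrm{id},1,G_\pa).
\end{equation}
Differentiating the first condition gives
\[
G(D_x^m+b)Z=(\pa_x\vartheta)Z+\vartheta D_{\pa_x\phi}Z .
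\]
The left hand side lies in $Z^\perp=\R Z\oplus\operatorname{ran}DZ$, so this determines $\pa_x\vartheta$ and $\pa_x\phi$. Hence \eqref{EqGaugeODE} is a smooth ordinary differential equation on the manifold of triples with $GZ=\vartheta Z$, with parameters in $\R_t\times\Sigma$.

For $t\leq T$ it is solved by $\phi=\mathrm{id}$ and the given identification. So it is solvable on $[0,x_1]$ for $t\leq T+\delta$. By fact (1), $G^{-1}(\phi^*D)G=D^m+a$ is the tractor connection of $\vartheta^2\phi^*\bar g$, and by \eqref{EqGbdy} it satisfies the gauge conditions.

The form $a$ is small for $t$ near $T$. When $T=0$, this follows from \eqref{EqTransport} and Lemma~\ref{LemmaData} by continuity in $x$. Thus \eqref{EqMetric} is close to $\bar g_m$, and $\phi$ is a diffeomorphism onto its image near $t=T$. Since $s(x_1)>1$, past directed causal curves cannot leave $[T,T+\delta]\times X$ through $x=x_1$. The image of this region therefore lies in the domain where \eqref{EqEin} holds.

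There $GI=I$, because this holds at $x=0$ and both sides are parallel in the $x$-direction. Hence $x=\la I,Z\ra=\vartheta\phi^*\Omega$, and $\vartheta^2\phi^*\bar g=x^2\phi^*g$. Lastly, \eqref{EqBC} holds: at $x=0$ we have $|dx|=1$ and $\bar g(\pa_x,\pa_i)=\chi(t)\la b_0Z,D_i^mZ\ra$, and this product vanishes by \eqref{EqBC} for the initial data.
\end{proof}

\begin{lemma}\label{LemmaCubic}
In radial gauge, $\bar g-\bar g_m=\cO(x^3)$ for $t\geq1$.
\end{lemma}

\begin{proof}
Here $b=0$, so $a=\cO(x)$, and $D_x^ma_i=(\cK-\cK_m)(\pa_x,\pa_i)$ annihilates $Z$ and $I$. At $x=0$, the vector $D_x^mZ=(0,dx,0)$ lies in the span of $Z$ and $I$. Therefore
\[
D_x^m(a_iD_x^mZ)=\cO(x),\qquad D_x^m(a_iZ)=a_iD_x^mZ .
\]
Integrating twice gives $a_iZ=\cO(x^3)$. Now use \eqref{EqMetric}.
\end{proof}

\section{Energy estimates}\label{SecEnergy}

Using $e_0$ and $e_1$, we regard all bundles as sums of tensor bundles of $\Sigma$. They have positive definite inner products and the derivatives $\pa_t,\pa_x,\sn$. Write
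\[
|v|_k^2=\sum_{i+j+l\leq k}\|\pa_t^i\pa_x^j\sn^lv(t)\|_{L^2(X)}^2,\qquad U_k(t)=\|u(t)\|_{H^k(X)}+(1-t)_+\|b_0\|_{H^{k+1}(X)} .
\]

By Lemma~\ref{LemmaAlg}, the Bianchi equation \eqref{EqBianchi} is a first order system for $u$ whose coefficients and right hand side depend only on the values of $a$ and $u$. Splitting $u$ into electric and magnetic parts with respect to $e_0$ gives the usual symmetric hyperbolic subsystem
\begin{equation}\label{EqSym}
S(a)u=R(a,u),\qquad S(a)=A^c\mathsf e_c(a),\qquad S(0)=\pa_t+s\pa_x+A^1\pa_x+A^B\sn_B .
\end{equation}
Here $R$ is smooth, $R(0,0)=0$, the $A^c$ are symmetric and parallel, $A^0=1$, and $\|A^1\|\leq1$. We need two properties, valid for small $a$.

First, the boundary terms in the $L^2$ energy identity for $S(a)$ have the right sign. At $x=x_1$ this follows from $s(x_1)>1$. At $x=0$ we have $dx=\la I,DZ\ra$, and $I$ represents $e_1\in E$, so the boundary matrix is exactly $A^1$. The flux $\la A^1u,u\ra$ is the $e_1$ component of the Bel--Robinson current, so it changes sign under the reflection $e_1\mapsto-e_1$. Condition \eqref{EqWBC} says that $u$ is invariant under this reflection. Hence the flux vanishes, and the same is true for $\pa_t^i\sn^lu$.

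Second, a Weyl tensor with $\xi^cv_{cdef}=0$ for a non-null $\xi$ vanishes. Indeed its dual satisfies the same equation, so $\xi\wedge v=0$, and thus $|\xi|^2v=0$. Since $dx$ is non-null for $x\leq x_h/2$, the full system \eqref{EqBianchi} gives
\begin{equation}\label{EqNormal}
\pa_xu=L(a)(\pa_tu,\sn u)+R'(a,u)\qquad\text{in }x\leq x_h/2,
\end{equation}
with $L,R'$ smooth and $R'(0,0)=0$.

\begin{prop}\label{PropEnergy}
There exist $c,C_*>0$ with the following property. If a solution in radial gauge satisfies $U_{10}\leq c$ on $[0,T]$, then for every $k$ and $t\leq T$,
\begin{gather}
\label{EqTame}|a|_k+|u|_k\leq C_kU_k,\\
\label{EqGrowth}U_k(t)\leq C_kU_k(0)\exp\Bigl(C_*t+C_k\int_0^tU_{10}\Bigr).
\end{gather}
\end{prop}

\begin{proof}
Gr\"onwall's inequality in $x$ and the Moser estimates, applied to \eqref{EqTransport}, show that $a$ is small and $\|a\|_{H^k(X)}\leq C_kU_k$. Equation \eqref{EqSym} expresses $\pa_t^{i+1}u$ through at most $i$ time derivatives of $a$ and $u$, and \eqref{EqTransport} then determines $\pa_t^{i+1}a$. Induction on $i$ gives \eqref{EqTame}.

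The product estimate used here and below follows from Sobolev embedding and interpolation between $U_{10}$ and $U_k$. It says that a product of two or more derivatives of $a$ and $u$, each of order $\leq k$ and of total order $\leq k+1$, is bounded in $L^2$ by $C_kU_{10}U_k$.

For \eqref{EqGrowth}, let $C$ denote constants independent of $k$. Set $U_{-1}=0$ and
\[
\ell_k=U_{k-1}+\|b_0\|_{H^{k+1}},\qquad \ell_k'=\ell_k+U_{10}U_k .
\]

\emph{Step 1: tangential derivatives.} Let $Y=\pa_t^i\sn^l$ with $i+l=k$, and apply $Y$ to \eqref{EqTransport}. The terms with $k$ derivatives on $a$ or $u$ are bounded pointwise by $C(|Ya|+|Yu|)$. Hence
\[
\|Ya\|\leq C\|Yu\|+C_k\ell_k .
\]
The commutator $[Y,S(0)]$ comes from the curvature of $\Sigma$ and has order $k-1$. The product estimate controls $[Y,S(a)-S(0)]u$. Thus $\|S(a)Yu\|\leq C\|Yu\|+C_k\ell'_k$. Let $E_k$ be the sum over these $Y$ of the energies of $Yu$ for the system $S(a)$. Then
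\[
\pa_tE_k\leq CE_k+C_k(\ell_k^2+U_{10}U_k^2).
\]

\emph{Step 2: normal derivatives.} Let $Y=\pa_x^j\sn^l$ with $j+l=k$ and $j\geq1$. Now \eqref{EqTransport} gives $\|Ya\|\leq C_k\ell_k$ directly. Also, $[Y,S(0)]=js'Y$ modulo terms of order $k-1$. So $S(a)Yu+js'Yu$ is the sum of a term bounded pointwise by $C|Yu|$ and a term bounded in $L^2$ by $C_k\ell_k'$.

Let $E_k^\perp$ be the sum of the energies of these $Yu$, weighted by a cutoff in $x$ which vanishes near $0$ and equals $1$ for $x\geq x_h/2$. By \eqref{EqS}, the term $js'Yu$ has a favorable sign, and we drop it. Repeated use of \eqref{EqNormal} bounds all derivatives of $u$ of order $k$ in $L^2(x\leq x_h/2)$ by $C_k(E_k^{1/2}+\ell_k)$. This controls the terms in which the cutoff is differentiated, and we obtain
\begin{gather*}
\pa_tE_k^\perp\leq CE_k^\perp+C_k(E_k+\ell_k^2+U_{10}U_k^2),\\
U_k^2\leq C_k(E_k+E_k^\perp+\ell_k^2).
\end{gather*}

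\emph{Step 3: conclusion.} For small $\delta_k>0$, the quantity $y_k=E_k+\delta_kE_k^\perp$ satisfies
\[
\pa_ty_k\leq(C+1+C_kU_{10})y_k+C_k\ell_k^2 .
\]
Take $2C_*=C+2$. Gr\"onwall's inequality and induction on $k$ give \eqref{EqGrowth}.
\end{proof}

\section{Reduction to master equations}\label{SecMaster}

In this section $t\geq1$. We associate with $h=g-g_m$ a family $\Psi$ of functions on $\cN$, one for each harmonic on $\Sigma$. We define $|\Psi|_k$ as above, with $\sn$ replaced by $(1+\lambda)^{1/2}$ and with the squares summed over the family.

\begin{prop}\label{PropMaster}
There is an integer $p\geq10$ such that the following holds at every time $t\geq1$ at which $U_p$ is small. Each member of $\Psi$ is smooth and satisfies the boundary condition of its type in \eqref{EqMaster}, and
\begin{gather}
\label{EqM1}|\Psi|_k\leq C_kU_{k+p}\ \text{ for all }k,\qquad |(\bar\Box-V)\Psi|_0\leq CU_p^2,\\
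\label{EqM2}U_0\leq C(|\Psi|_p+U_p^2).
\end{gather}
\end{prop}

The proof occupies the rest of the section. Call a smooth quantity $v$ \emph{quadratic} if for each $k$ there is $k'$ such that $|v|_k\leq CU_{k'}^2$ whenever $U_{k'}$ is small. Call it \emph{controlled} if instead $|v|_k\leq C(|\Psi|_{k'}+U_{k'}^2)$. Both classes are preserved by differentiation, by integration from $x=0$, and by multiplication by smooth functions of $x$ with polynomial bounds in $\lambda$. By Hardy's inequality, they are also preserved by division by $x$, $s$ or $\mu$ whenever the quotient is smooth.

Let $\bar h=x^2h$, which is $\cO(x^3)$ by Lemma~\ref{LemmaCubic}. Let $\cE$ be the linearization of $\Ric(g)+3g$ at $g_m$, applied to $h$. In the frame $x\pa_x,x\pa_i$, the components of $\Ric(g)+3g$ are smooth functions of $\bar h$ and its first two derivatives along this frame. Since $g$ and $g_m$ both solve \eqref{EqEin},
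\begin{equation}\label{EqErr}
x^2\cE\ \text{ is quadratic, and }\ x^2\cE=\cO(x^6).
\end{equation}
We write $\simeq$ for equality up to linear differential expressions in $\cE$ whose coefficients are polynomially bounded in $\lambda$ and become smooth after multiplication by a power of $x$. If $v$ is smooth and $v\simeq0$, then $v$ is quadratic.

We use the standard decomposition of tensors on $\Sigma$. Let $Y$ run over the normalized eigenfunctions, $\omega$ over the normalized coclosed eigenforms of degree $1$, and $\tau$ over a basis of the finite-dimensional space of trace-free, divergence-free symmetric tensors. One-forms expand in $dY$ and $\omega$. Trace-free symmetric tensors expand in $(\sn^2Y)^\circ$, $\sn_{(A}\omega_{B)}$ and $\tau$, where ${}^\circ$ denotes the trace-free part. The first two have squared norms $\lambda(\lambda+2)/2$ and $(\lambda+2)/2$, so the constant function is the only exceptional harmonic. The linearized operator respects this decomposition.

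Below, $\nabla$, $\Box$, $\tr$, the area form $\varepsilon$, and the indices $a,b$ refer to the metric $-f\,d\tilde t^2+f^{-1}dr^2$ on $\cN$. Thus, with $f'=df/dr$,
\[
\Box=x^2\bar\Box,\qquad \nabla r=-(\mu\pa_x-s\pa_t),\qquad\nabla_a\nabla_br=\tfrac12f'g_{ab},\qquad rf'-2f=2+6mx .
\]
In each sector we find a smooth vector field $\xi=\cO(x^2)$ such that, for $h^\flat=h-\mathcal L_\xi g_m$,
\begin{equation}\label{EqGoal}
x^2h^\flat\quad\text{and}\quad(x^{-2}\xi^x)|_{x=0}\quad\text{are controlled.}
\end{equation}

\subsection{Tensor and vector type perturbations}

For $h=r\Psi\tau$ we have $\Psi=\cO(x^2)$. The linearized equation is $\Div(r^2\nabla(\Psi/r))\simeq0$, that is,
\[
\bar\Box\Psi\simeq rf'\Psi=(2x^{-2}+2mx)\Psi .
\]
Here \eqref{EqGoal} holds with $\xi=0$.

A vector type perturbation has the form $h=2r^2(j\otimes_s\omega+J\sn_{(A}\omega_{B)})$, with $j,J=\cO(x^3)$. Take $\xi=J\omega^\sharp$, with the index raised by $\gamma$. Then $h^\flat=2r^2w\otimes_s\omega$ with $w=j-dJ$. The mixed components of the linearized equation are
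\[
\nabla^b\bigl(r^4(dw)_{ab}\bigr)+(\lambda+2)r^2w_a\simeq0;
\]
see \cite{GS,KI}. Define $\Psi$ by $dw=r^{-3}\Psi\varepsilon$. Since $dw=dj=\cO(x^2)$, we have $\Psi=\cO(x)$. The equation becomes
\[
(\lambda+2)w_a\simeq-r^{-2}\varepsilon_{ab}\nabla^b(r\Psi),
\]
which proves \eqref{EqGoal}. Its exterior derivative is $\Div(r^{-2}\nabla(r\Psi))\simeq(\lambda+2)r^{-3}\Psi$, that is, $\bar\Box\Psi\simeq(\lambda-6mx)\Psi$.

\subsection{Scalar type perturbations}

Let $\lambda>0$ and
\[
h=h_{ab}Y+2r^2j\otimes_sdY+r^2\bigl(KY\gamma+J(\sn^2Y)^\circ\bigr),\qquad j,J,K=\cO(x^3).
\]
Take
\[
\xi=r^2\bigl(j^a-\tfrac12\nabla^aJ\bigr)Y\pa_a+\tfrac12J(dY)^\sharp=\cO(x^2).
\]
Then $h^\flat=h_{ab}Y+r^2KY\gamma$, with new coefficients $h_{ab}$ and $K$. The function $\rho=rK/2$ is smooth, and
\begin{equation}\label{EqRho}
\rho Y=x^{-2}\xi^x\quad\text{at }x=0 .
\end{equation}

Regard $(h_{ab},\rho)$ as the variation $\delta$ of a warped product $g_{ab}+R^2\gamma$ at $R=r$. The linearized Ricci tensor has the following components \cite{GS,MaP}.
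\begin{itemize}
\item On $\cN$, it is $Y\delta(\Ric_{ab}-2R^{-1}\nabla_a\nabla_bR)+\frac12\lambda r^{-2}h_{ab}Y$.
\item On $\Sigma$, it is $-Y\delta(R\Box R+|\nabla R|^2)\gamma+\frac12\lambda KY\gamma-\frac12(\tr h)\sn^2Y$.
\item The mixed part is $\frac12(\nabla^bh_{ab}-\nabla_a\tr h+r^{-1}\nabla_ar\tr h-\nabla_aK)\,dY$.
\end{itemize}
Hence
\begin{gather}
\label{EqP1}\tr h\simeq0,\qquad \nabla^bh_{ab}\simeq\nabla_aK,\\
\label{EqP2}\delta(\nabla_a\nabla_bR)^\circ\simeq\frac\lambda{4r}h_{ab},\qquad \delta(R\Box R+|\nabla R|^2-3R^2)\simeq\frac\lambda2K .
\end{gather}

Define the mass function by $|\nabla R|^2=R^2-1-2\fm/R$, so that
\begin{equation}\label{EqDm}
-2r^{-1}\delta\fm=2\nabla r\cdot\nabla\rho-h(\nabla r,\nabla r)-f'\rho .
\end{equation}
Since $\fm$ is constant on the background, $\delta\fm$ is unaffected by the part of $\xi$ tangent to $\cN$. Before that part is subtracted, $\rho=\cO(x^2)$ and $h(\nabla r,\nabla r)=\cO(x)$. Thus $\delta\fm$ is smooth, and so are
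\[
z=-4\lambda^{-1}\delta\fm,\qquad\psi=z-2\rho,\qquad\Psi=\psi/H .
\]

For every warped product,
\begin{equation}\label{EqMassId}
\nabla_a\fm=-\tfrac12\bigl(R\Box R+|\nabla R|^2-3R^2+1\bigr)\nabla_aR-R(\nabla_a\nabla_bR)^\circ\nabla^bR .
\end{equation}
Varying this identity and using \eqref{EqP2} gives
\begin{equation}\label{EqZ}
\nabla_az\simeq h_{ab}\nabla^br+K\nabla_ar .
\end{equation}
Contract with $\nabla r$ and eliminate $h(\nabla r,\nabla r)$ by \eqref{EqDm}. Since $H=\lambda+rf'-2f$, the result is
\begin{equation}\label{EqRec}
xH\rho\simeq(\mu\pa_x-s\pa_t)\psi-\tfrac12\lambda x\psi .
\end{equation}
The error here is $r^4$ times a smooth linear combination of the components of $x^2\cE$. By \eqref{EqErr} it is $\cO(x^2)$. Evaluating \eqref{EqRec} at $x=0$ therefore gives the boundary condition $\pa_x\psi=0$ exactly.

Next, take the divergence of \eqref{EqZ}, and expand the last equation of \eqref{EqP2}. Using \eqref{EqP1} and \eqref{EqDm}, we find
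\[
\Box z\simeq2\nabla r\cdot\nabla K+f'K,\qquad \Box\rho\simeq\nabla r\cdot\nabla K+\Bigl(6-\frac{2f'}r\Bigr)\rho-\frac{\lambda\psi}{2r^2}.
\]
It follows that $\bar\Box\psi\simeq\lambda\psi+12mx\rho$. By \eqref{EqRec}, this is
\begin{equation}\label{EqZerilli}
\overline{\Div}\bigl(H^{-2}\bar\nabla\psi\bigr)\simeq\lambda(\lambda+2)H^{-3}\psi,
\end{equation}
where the bars refer to $-dt^2+(dx-s\,dt)^2$. For $\Psi=\psi/H$, this is the scalar type master equation.

By \eqref{EqRec}, $\rho$ and $z$ are controlled. By \eqref{EqP1} and \eqref{EqZ}, so are the trace of $x^2h_{ab}$ and its contraction with $\nabla r$. In two dimensions, a trace-free symmetric tensor $k$ satisfies
\[
|\nabla r|^2k=2\,dr\otimes_sk(\nabla r,\cdot)-k(\nabla r,\nabla r)g_{ab}.
\]
Dividing by $\mu$ shows that $x^2h_{ab}$ is controlled. Together with \eqref{EqRho}, this proves \eqref{EqGoal}.

\subsection{The constant harmonic}

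Let $h=h_{ab}+r^2K\gamma$. There is no master function in this sector. Equations \eqref{EqP2}, \eqref{EqDm} and \eqref{EqMassId} hold with $\lambda=0$, so $\nabla\delta\fm\simeq0$.

Write $\bar h=x^3\bar h_3+\cO(x^4)$ and $K=x^3K_3+\cO(x^4)$. Then \eqref{EqDm} gives
\[
\delta\fm|_{x=0}=\tfrac12(\bar h_{3,xx}+3K_3).
\]
Passing to the normal form \eqref{EqFG} changes $x$ by a factor $1+x^3\bar h_{3,xx}/6$, relative to the corresponding change for $g_m$. So $h$ changes $g_{(3)}$ by $\bar h_{3,ij}+\frac13\bar h_{3,xx}g_{(0)ij}$. This tensor is trace-free, hence its $(\pa_t,\pa_t)$ component is $2K_3+\frac23\bar h_{3,xx}$. By \eqref{EqMass}, $\delta\fm|_{x=0}$ is the difference of the total masses of $g$ and $g_m$, which is zero. Thus $\delta\fm$ is quadratic.

Take $\xi=-\frac12xK\pa_x+\theta\pa_t$. The first term removes $K$. The second contributes $-2s\pa_x\theta$ to the $(\pa_x,\pa_x)$ component of $x^2\mathcal L_\xi g_m$, so we can choose $\theta=\cO(x^3)$ such that $h^\flat_{xx}=0$. Then $\xi=\cO(x^3)$ and $x^2h^\flat=\cO(x^2)$.

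The vector field $\varepsilon^{ab}\nabla_bR$ equals $\pm(1-\frac12\tr h^\flat)\pa_t$ to first order. Its deformation tensor is linear in $(\nabla^2R)^\circ$. Hence \eqref{EqP2} gives, on $\cN$,
\[
\mathcal L_{\pa_t}h^\flat-\tfrac12\mathcal L_{(\tr h^\flat)\pa_t}g_m\simeq0 .
\]
The $(\pa_x,\pa_x)$ component reads $s\pa_x\tr h^\flat\simeq0$, so $\tr h^\flat$ is quadratic. For $k=x^2h^\flat$ we have, by \eqref{EqDm},
\[
-k_{tt}-2sk_{tx}=\tr h^\flat,\qquad s^2k_{tt}-2s\mu k_{tx}=2x^3\delta\fm .
\]
This system has determinant $2s$. Hence $k$ is quadratic, and \eqref{EqGoal} holds.

\subsection{Return to the radial gauge}

The bounds \eqref{EqM1} follow from the formulas above and \eqref{EqTame}. To prove \eqref{EqM2}, sum over all harmonics:
\begin{equation}\label{EqSplit}
\bar h=x^2h^\flat+\mathcal L_\xi\bar g_m+\varphi\bar g_m,\qquad\varphi=-2\xi^x/x .
\end{equation}
By \eqref{EqGoal}, $x^2h^\flat$ is controlled, and so is the $1$-jet of $(\xi,\varphi)$ at $x=0$.

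For any metric $\bar g'$ near $\bar g_m$, identify its tractor bundle with $\cT_m$ by using the square root of $\bar g_m^{-1}\bar g'$ on the middle summand. Write its connection as $D^m+\fa(\bar g')$. Then $\fa$ is a non-linear differential operator of order two. Let $\fa'$ be its linearization at $\bar g_m$.

For a section $\zeta$ of $\mathfrak{so}(\cT_m)$, define a vector field $\xi_\zeta$ by $D^m_{\xi_\zeta}Z=\zeta Z$ mod $Z$, and put
\[
\tilde D\zeta=D^m\zeta+\cK_m(\xi_\zeta,\cdot).
\]
This is a smooth, stationary linear connection, known from the deformation theory of Cartan geometries \cite{Ca}. We use it in two ways.

First, the connection $D^m+a$ is conjugate to $D^m+\fa(\bar g)$ by an isometry which fixes $Z$. By Lemma~\ref{LemmaAlg}, this isometry is a smooth function of $a$, equal to the identity at $a=0$. Therefore
\[
a=\fa'(\bar h)+\tilde D\zeta_1+(\text{quadratic}),
\]
where $\zeta_1Z=0$ and $\zeta_1$ is linear in $a$. In particular $\zeta_1|_{x=0}=0$.

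Second, pull back $\cT_m$ by the flow of $\xi$, and compare fibers by parallel transport. To first order this changes $D^m$ by $\cK_m(\xi,\cdot)$ and $Z$ by $D_\xi^mZ$. By naturality and fact (1), the result is isomorphic to the tractor bundle of the metric obtained by applying the flow and rescaling with $\varphi$. The isomorphism preserves the line $\R Z$ and depends only on the $1$-jet of $(\xi,\varphi)$. Differentiating it gives a section $\zeta_2$, linear in this $1$-jet, with $\xi_{\zeta_2}=\xi$ and
\[
\fa'(\mathcal L_\xi\bar g_m+\varphi\bar g_m)=\tilde D\zeta_2 .
\]

With $\zeta=\zeta_1+\zeta_2$, equation \eqref{EqSplit} now shows that $a-\tilde D\zeta$ and $\zeta|_{x=0}$ are controlled. The gauge condition $a(\pa_x)=0$ then shows that $\tilde D_x\zeta$ is controlled. This is a linear ordinary differential equation in $x$, so $\zeta$ is controlled, and hence so is $a$.

Finally, the curvature of $D^m+a$ determines $xW$ by fact (3). Hardy's inequality gives $\|u\|_{L^2}\leq C|a|_2$. This proves \eqref{EqM2} and completes the proof of Proposition~\ref{PropMaster}.

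\section{Absence of resonances in $\Im\sigma\geq-\alpha$}\label{SecRes}

We now prove Theorem~\ref{ThmRes}. Put $c_0=2$ for the tensor type and $c_0=0$ otherwise. By \eqref{EqBox} and \eqref{EqMaster},
\[
P(\sigma)=\cA+\lambda+V_0-\sigma^2-i\sigma B,\qquad \cA=-\pa_x\mu\pa_x+c_0x^{-2},\qquad B=2s\pa_x+s',
\]
where $V_0$ is real and bounded uniformly in $\lambda$. The scalar type boundary condition is $v'(0)=-\beta_\lambda v(0)$, with $\beta_\lambda=6m/(\lambda+2)$. We put $\beta_\lambda=0$ for the other types.

Write $F=P(\sigma)v$ and $\eta=\Im\sigma$. Until Section~\ref{SubsecBeyond}, norms and inner products are taken over $(0,x_h)$.

\subsection{Positivity and boundary pairing}

We have
\[
q(v):=\la\cA v,v\ra=q_0(v)-\beta_\lambda|v(0)|^2,\qquad q_0(v)=\int\mu|v'|^2+c_0x^{-2}|v|^2 .
\]
The form $\cQ(v)=\la P(0)v,v\ra$ is strictly positive for $v\neq0$. For the tensor type this follows from $V=rf'>0$ on $(0,x_h]$. For the vector and scalar types, integration by parts gives, respectively,
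\begin{align*}
\cQ(v)&=\int\mu x^2|(v/x)'|^2+(\lambda+2)|v|^2,\\
\cQ(v)&=\int\mu H^{-2}|(Hv)'|^2+\lambda(\lambda+2)H^{-1}|v|^2 .
\end{align*}
Since $\Re(\bar vBv)=(s|v|^2)'$, we also have
\begin{equation}\label{EqPairing}
\Re\bigl(i\bar\sigma\la F,v\ra\bigr)=\eta\bigl(\cQ(v)+|\sigma|^2\|v\|^2\bigr)+|\sigma|^2|v(x_h)|^2 .
\end{equation}
In particular,
\begin{equation}\label{EqUpper}
\|v\|+|v(x_h)|\leq2\|F\|\qquad\text{for }\eta\geq1 .
\end{equation}

\begin{lemma}\label{LemmaNoModes}
Suppose $\eta\geq0$, and $v\in H^1(0,x_h)$ satisfies $P(\sigma)v=0$. For the scalar and vector types, assume also the boundary condition. Then $v=0$.
\end{lemma}

\begin{proof}
For the tensor type, the indicial roots at $x=0$ are $2$ and $-1$, so $v\in H^1$ forces $v=\cO(x^2)$. At $x_h$, the indicial roots are $0$ and $i\sigma/\kappa$, where $\kappa=s'(x_h)$. The solution belonging to the second root, which is logarithmic if $\sigma=0$, is not in $H^1$. Thus a non-zero $v$ is smooth and has $v(x_h)\neq0$. Then \eqref{EqPairing} gives $\sigma=0$. But this implies $\cQ(v)=0$, a contradiction.
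\end{proof}

\subsection{Uniform estimates outside the black hole}

The next estimate holds at all frequencies, including the trapped ones.

\begin{lemma}\label{LemmaComm}
There exist $\delta,C>0$ such that $\|v\|_{H^1}\leq C(\|v\|+\|F\|)$ for $-\delta/2\leq\eta\leq1$.
\end{lemma}

\begin{proof}
Integrate by parts, using $s(0)=0$, $s'(0)=1$, $\mu(x_h)=0$, and $2s'\mu-s\mu'=2s'$. This gives
\begin{align*}
\Re\la Bv,\cA v\ra&=2\int s'|v'|^2+\Re\int s''\mu v\bar v'-\beta_\lambda|v(0)|^2\\
&\qquad+c_0\Bigl(2\int sx^{-3}|v|^2+x_h^{-2}|v(x_h)|^2\Bigr).
\end{align*}
By \eqref{EqS} and the trace inequality $|v(0)|^2\leq C\|v\|\|v\|_{H^1}$, it follows that
\begin{equation}\label{EqComm}
\Re\la Bv,\cA v\ra\geq c_1\|v'\|^2-C\|v\|^2,\qquad c_1>0 .
\end{equation}

Now compute
\begin{align*}
\Re\bigl((i\bar\sigma+\delta)\la F-V_0v,\cA v\ra\bigr)
&=(\eta+\delta)\bigl(\|\cA v\|^2+\lambda q(v)\bigr)+(\eta|\sigma|^2-\delta\Re\sigma^2)q(v)\\
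&\qquad+|\sigma|^2\Re\la Bv,\cA v\ra-\delta\Re\bigl(i\sigma\la Bv,\cA v\ra\bigr).
\end{align*}
Since $\lambda\beta_\lambda$ is bounded, $\lambda q(v)\geq-C|v(0)|^2$. The second term on the right is at least
\[
-2\delta|\sigma|^2q_0(v)-C|\sigma|^2|v(0)|^2,
\]
and $q_0(v)\leq C\|v\|_{H^1}^2$ by Hardy's inequality. The last term is bounded in absolute value by $\frac\delta4\|\cA v\|^2+C\delta|\sigma|^2\|v\|_{H^1}^2$. Fix $\delta$ small compared with $c_1$. Then \eqref{EqComm} and the Cauchy--Schwarz inequality give
\begin{equation}\label{EqComm2}
\|\cA v\|^2+|\sigma|^2\|v'\|^2\leq C(1+|\sigma|^2)\bigl(\|v\|\|v\|_{H^1}+\|F\|^2\bigr).
\end{equation}

We also have
\[
\|v'\|^2\leq C\bigl(\|\cA v\|^2+\|v\|\|v\|_{H^1}\bigr).
\]
On $(0,x_h/2)$ this follows from the formula for $q(v)$. On $(x_h/2,x_h)$ it follows from Hardy's inequality for $\mu v'$, which vanishes at $x_h$. We may therefore replace $|\sigma|^2$ by $1+|\sigma|^2$ on the left of \eqref{EqComm2}. This proves the lemma.
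\end{proof}

\begin{lemma}\label{LemmaExt}
There exist $\alpha,C>0$ such that $\|v\|+|v(x_h)|\leq C\|F\|$ for $\eta\geq-\alpha$.
\end{lemma}

\begin{proof}
By \eqref{EqUpper} and Lemma~\ref{LemmaComm}, it suffices to bound $\|v\|$ for $\eta\leq1$. If this fails, there are $m_j,\lambda_j,\sigma_j,v_j$, all of one type, with
\[
-1/j\leq\eta_j\leq1,\qquad\|v_j\|=1,\qquad\|F_j\|\to0 .
\]
By Lemma~\ref{LemmaComm}, the $v_j$ are bounded in $H^1$. Extend them by constants past $x_h(m_j)$. Along a subsequence, $m_j$ converges, and $v_j\to v\neq0$ uniformly and weakly in $H^1$.

Suppose first that $\sigma_j$ is bounded. Testing the equation against a function which is not orthogonal to $v$ shows that $\lambda_j$ is bounded. We may then assume that $\lambda_j$ is constant and that $\sigma_j$ converges. For the scalar and vector types, $v_j$ is bounded in $H^2$ near $x=0$, so the boundary condition passes to the limit. This contradicts Lemma~\ref{LemmaNoModes}.

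Suppose instead that $|\sigma_j|\to\infty$, and divide the equation by $\sigma_j$. The same test shows that $\nu_j=(\lambda_j-\sigma_j^2)/\sigma_j$ is bounded, so we may assume $\nu_j\to\nu$. Then $\lambda_j/|\sigma_j|^2\to1$, and
\[
\Im\nu=-\lim_{j\to\infty}\eta_j\bigl(1+\lambda_j/|\sigma_j|^2\bigr)\leq0 .
\]
In the limit we obtain $Bv=-i\nu v$ on $(0,x_h)$. Hence $(s|v|^2)'=(\Im\nu)|v|^2\leq0$. Since $s|v|^2$ vanishes at $x=0$, this forces $v=0$, again a contradiction.
\end{proof}

\subsection{Estimates beyond the horizon, and decay}\label{SubsecBeyond}

\begin{proof}[Proof of Theorem~\ref{ThmRes}]
It remains to estimate $v$ on $[x_h,x_1]$. Put
\[
\theta=\int_{x_h}^x\frac{dx}{1+s},\qquad w=e^{-i\sigma\theta}v,\qquad \tilde F=e^{-i\sigma\theta}F .
\]
The equation becomes $-(\mu w')'-2i\sigma w'+Vw=\tilde F$. For $e=-\mu|w'|^2+(1+\lambda)|w|^2$ it gives
\[
\tfrac12e'+(ss'+2\eta)|w'|^2=\Re\bigl((\tilde F-(V-\lambda-1)w)\bar w'\bigr).
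\]
After decreasing $\alpha$, the coefficient $ss'+2\eta$ has a positive lower bound. So $e'\leq C(e+|\tilde F|^2)$, and Gr\"onwall's inequality yields
\[
|w(x)|^2\leq C\Bigl(|v(x_h)|^2+\int_{x_h}^x|\tilde F|^2\Bigr).
\]
Since $\theta$ is increasing and $\eta\geq-\alpha$, this implies $|v(x)|\leq C(|v(x_h)|+\|F\|_{L^2(0,x_1)})$. Lemma~\ref{LemmaExt} finishes the proof.
\end{proof}

Decrease $\alpha$ once more, so that $\alpha<\kappa$ and Theorem~\ref{ThmRes} holds in a slightly larger half plane.

\begin{cor}\label{CorDecay}
Let $\Psi$ be smooth on $[1,T]\times[0,x_1]$, vanish near $t=1$, and satisfy the boundary condition of its type. Then, with norms over this rectangle and $C$ independent of $T$ and $\lambda$,
\[
\|e^{\alpha t}\Psi\|_{L^2}\leq C\|e^{\alpha t}(\bar\Box-V)\Psi\|_{L^2}.
\]
\end{cor}

\begin{proof}
Consider the solution of $P(\sigma)v=0$ which satisfies the boundary condition at $0$, and the one which is smooth at $x_h$. Suitably normalized, they are holomorphic in $\Im\sigma>-\kappa$. By Theorem~\ref{ThmRes} they are independent for $\Im\sigma\geq-\alpha$. Variation of constants thus solves $P(\sigma)v=F$ for smooth $F$ supported away from $0$ and $x_h$. By density and Theorem~\ref{ThmRes}, we obtain a bounded holomorphic family $R(\sigma)$ of operators on $L^2(0,x_1)$. It satisfies $R(\sigma)P(\sigma)v=v$ for all $v$ as in that theorem.

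By Plancherel's theorem, $R(\sigma)$ defines a bounded convolution operator $\mathcal R$ on $e^{-\alpha t}L^2(\cN)$. By the Paley--Wiener theorem, the restriction of $\mathcal RF$ to $t<T'$ depends only on the restriction of $F$ to $t<T'$. Given $T'<T$, cut off $\Psi$ in $(T',T)$ to obtain a compactly supported $\Psi_1$. Then $\Psi_1=\mathcal R(-\bar\Box+V)\Psi_1$, which gives the estimate on $[1,T']$. Now let $T'\to T$.
\end{proof}

\section{Proof of non-linear stability}\label{SecProof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
Let $C_*$, $p$ and $\alpha$ be as in Propositions~\ref{PropEnergy} and \ref{PropMaster} and Corollary~\ref{CorDecay}. None of them depends on $N$. Choose $n>p$ so large that
\begin{equation}\label{EqChoice}
\frac{p+1}{n-p}(C_*+\alpha)\leq\frac\alpha{12},
\end{equation}
and put $N=n+11$. By Lemma~\ref{LemmaData}, $U_n(0)\leq C\eps$. By Lemma~\ref{LemmaExtend}, there is a solution in radial gauge on some $[0,T]\times X$ which satisfies
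\begin{equation}\label{EqBoot}
U_p(t)\leq\eps^{2/3}e^{-2\alpha t/3},\qquad0\leq t\leq T .
\end{equation}
We show that \eqref{EqBoot} implies the stronger bound
\begin{equation}\label{EqImproved}
U_p(t)\leq C\eps e^{-2\alpha t/3},\qquad0\leq t\leq T,
\end{equation}
with $C$ independent of $T$.

For small $\eps$ we have $\int_0^TU_{10}\leq1$, so Proposition~\ref{PropEnergy} gives
\begin{equation}\label{EqHigh}
U_n(t)\leq C\eps e^{C_*t}.
\end{equation}
This proves \eqref{EqImproved} for $t\leq3$, so assume $T>3$. Multiply $\Psi$ by a function of $t$ which vanishes near $1$ and equals $1$ for $t\geq2$. Apply Corollary~\ref{CorDecay} and sum over all harmonics. The cutoff contributes at most $C\eps$ by \eqref{EqM1} and \eqref{EqHigh}. By \eqref{EqM1} and \eqref{EqBoot}, the source is bounded by $C\eps^{4/3}e^{-4\alpha t/3}$. Therefore
\[
\int_2^Te^{2\alpha t}|\Psi|_0^2\,dt\leq C\eps^2 .
\]

On the other hand, $|\Psi|_{n-p}\leq C\eps e^{C_*t}$. On each unit time interval in $[2,T]$, we interpolate to bound the spacetime $H^{p+1}$ norm of $\Psi$, and then use Sobolev embedding in $t$. By \eqref{EqChoice}, this gives
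\[
|\Psi|_p\leq C\eps e^{-11\alpha t/12},\qquad 2\leq t\leq T .
\]
Now \eqref{EqM2} and \eqref{EqBoot} give $U_0\leq C\eps e^{-11\alpha t/12}$. Interpolating with \eqref{EqHigh} yields $U_p\leq C\eps e^{-5\alpha t/6}$, which proves \eqref{EqImproved}.

Take $\eps_0$ so small that $C\eps_0^{1/3}\leq\frac12$. Continue the solution in radial gauge to a maximal interval $[0,T_*)$ on which \eqref{EqBoot} holds, and suppose $T_*<\infty$. By Proposition~\ref{PropEnergy}, all derivatives of $a$ and $u$ are bounded, so the solution extends smoothly to $t=T_*$. Lemma~\ref{LemmaExtend} extends it further. By \eqref{EqImproved} and continuity, \eqref{EqBoot} persists for a short time. This contradiction shows that $T_*=\infty$.

Since $U_{10}$ is integrable, \eqref{EqGrowth} gives $U_k\leq C_ke^{C_*t}$ for every $k$, with constants depending on the data. Interpolation with \eqref{EqImproved} gives $U_k\leq C_ke^{-\alpha t/2}$ for every $k$. By \eqref{EqTame}, \eqref{EqMetric} and Sobolev embedding, the theorem holds with $\beta=\alpha/2$.
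\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} A. Ashtekar and A. Magnon, \emph{Asymptotically anti-de Sitter space-times}, Class. Quantum Grav. 1 (1984).

\bibitem{BEG} T. N. Bailey, M. G. Eastwood and A. R. Gover, \emph{Thomas's structure bundle for conformal, projective and related structures}, Rocky Mountain J. Math. 24 (1994).

\bibitem{BM} D. Birmingham and S. Mokhtari, \emph{Stability of topological black holes}, Phys. Rev. D 76 (2007).

\bibitem{BR} P. Bizo\'n and A. Rostworowski, \emph{Weakly turbulent instability of anti-de Sitter spacetime}, Phys. Rev. Lett. 107 (2011).

\bibitem{BLP} D. R. Brill, J. Louko and P. Peld\'an, \emph{Thermodynamics of $(3+1)$-dimensional black holes with toroidal or higher genus horizons}, Phys. Rev. D 56 (1997).

\bibitem{Ca} A. \v Cap, \emph{Infinitesimal automorphisms and deformations of parabolic geometries}, J. Eur. Math. Soc. 10 (2008).

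\bibitem{CY} P. M. Chesler and L. G. Yaffe, \emph{Numerical solution of gravitational dynamics in asymptotically anti-de Sitter spacetimes}, J. High Energy Phys. 07 (2014).

\bibitem{DR} M. Dafermos and I. Rodnianski, \emph{Lectures on black holes and linear waves}, Clay Math. Proc. 17 (2013).

\bibitem{DHMS} \'O. J. C. Dias, G. T. Horowitz, D. Marolf and J. E. Santos, \emph{On the nonlinear stability of asymptotically anti-de Sitter solutions}, Class. Quantum Grav. 29 (2012).

\bibitem{DW} J. Dunn and C. Warnick, \emph{Stability of the toroidal AdS Schwarzschild solution in the Einstein--Klein--Gordon system}, preprint (2018).

\bibitem{Fa} A. J. Fang, \emph{Nonlinear stability of the slowly-rotating Kerr--de Sitter family}, arXiv:2112.07183.

\bibitem{FG} C. Fefferman and C. R. Graham, \emph{The ambient metric}, Ann. of Math. Stud. 178, Princeton University Press, 2012.

\bibitem{Fr1} H. Friedrich, \emph{Einstein equations and conformal structure: existence of anti-de Sitter-type space-times}, J. Geom. Phys. 17 (1995).

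\bibitem{Fr2} H. Friedrich, \emph{On the AdS stability problem}, Class. Quantum Grav. 31 (2014).

\bibitem{GS} U. H. Gerlach and U. K. Sengupta, \emph{Gauge-invariant perturbations on most general spherically symmetric space-times}, Phys. Rev. D 19 (1979).

\bibitem{GH} O. Graf and G. Holzegel, \emph{Linear stability of Schwarzschild--anti-de Sitter spacetimes I--III}, preprints (2024).

\bibitem{Hi} P. Hintz, \emph{Nonlinear stability of subextremal Kerr black holes}, arXiv:2606.28253.

\bibitem{HPV} P. Hintz, O. Petersen and A. Vasy, \emph{Conditional non-linear stability of Kerr--de Sitter spacetimes in the full subextremal range}, arXiv:2508.06620.

\bibitem{HV1} P. Hintz and A. Vasy, \emph{Asymptotics for the wave equation on differential forms on Kerr--de Sitter space}, J. Differential Geom. 110 (2018).

\bibitem{HV2} P. Hintz and A. Vasy, \emph{The global non-linear stability of the Kerr--de Sitter family of black holes}, Acta Math. 220 (2018).

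\bibitem{HK} G. Holzegel and C. Kauffman, \emph{A note on the wave equation on black hole spacetimes with small non-decaying first order terms}, arXiv:2005.13644.

\bibitem{HLSW} G. Holzegel, J. Luk, J. Smulevici and C. Warnick, \emph{Asymptotic properties of linear field equations in anti-de Sitter space}, Comm. Math. Phys. 374 (2020).

\bibitem{HS1} G. Holzegel and J. Smulevici, \emph{Decay properties of Klein--Gordon fields on Kerr--AdS spacetimes}, Comm. Pure Appl. Math. 66 (2013).

\bibitem{HS2} G. Holzegel and J. Smulevici, \emph{Quasimodes and a lower bound on the uniform energy decay rate for Kerr--AdS spacetimes}, Anal. PDE 7 (2014).

\bibitem{HS3} G. Holzegel and J. Smulevici, \emph{Stability of Schwarzschild--AdS for the spherically symmetric Einstein--Klein--Gordon system}, Comm. Math. Phys. 317 (2013).

\bibitem{KM} C. Kehle and G. Moschidis, \emph{Weakly turbulent dynamics on Schwarzschild--AdS black hole spacetimes}, arXiv:2604.12118.

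\bibitem{KI} H. Kodama and A. Ishibashi, \emph{A master equation for gravitational perturbations of maximally symmetric black holes in higher dimensions}, Prog. Theor. Phys. 110 (2003).

\bibitem{MaP} K. Martel and E. Poisson, \emph{Gravitational perturbations of the Schwarzschild spacetime: a practical covariant and gauge-invariant formalism}, Phys. Rev. D 71 (2005).

\bibitem{Ma} G. Mavrogiannis, \emph{Morawetz estimates without relative degeneration and exponential decay on Schwarzschild--de Sitter spacetimes}, Ann. Henri Poincar\'e 24 (2023).

\bibitem{MP} G. Michalogiorgakis and S. S. Pufu, \emph{Low-lying gravitational modes in the scalar sector of the global AdS$_4$ black hole}, J. High Energy Phys. 02 (2007).

\bibitem{Mo} G. Moschidis, \emph{A proof of the instability of AdS for the Einstein--massless Vlasov system}, Invent. Math. 231 (2023).

\bibitem{ST} O. Sarbach and M. Tiglio, \emph{Gauge-invariant perturbations of Schwarzschild black holes in horizon-penetrating coordinates}, Phys. Rev. D 64 (2001).

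\bibitem{Sz} J. Szeftel, \emph{Kerr stability in the full subextremal range}, arXiv:2609.40068.

\end{thebibliography}
\end{document}
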